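\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{introthm}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\reg}{reg}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}
\title[Higher cycles on cubic fourfolds]{Higher cycles on cubic fourfolds and the local Bloch--Kato conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct higher Chow cycles on an arbitrary smooth cubic fourfold over a $p$-adic field whose regulators span the image of the Bloch--Kato exponential. We deduce the local Bloch--Kato conjecture for $K_1$, and a finiteness theorem for torsion cycles, when $p\geq5$ and the reduction is good and not supersingular.
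\end{abstract}
\maketitle

\section*{Introduction}

The Kuga--Satake method has proved the Tate conjecture for K3 surfaces in all characteristics, and for cubic fourfolds in odd characteristic \cite{Ch,MP,KM}. This note concerns the statement one step higher in $K$-theory. Let $Y$ be a smooth cubic fourfold over a finite extension $K$ of $\Q_p$. For each prime $\ell$ there is a regulator
\[
\reg_\ell:\CH^3(Y,1)\otimes\Q_\ell\longrightarrow H^1\bigl(K,H^4(Y_{\bar K},\Q_\ell(3))\bigr).
\]
For $\ell=p$, Bloch and Kato \cite{BK} single out the subspace $H^1_g$ of de Rham extensions, and inside it the image $H^1_e$ of their exponential map. The local form of their Conjecture 5.3 (condition H1 of \cite{SS}) asks that regulators span $H^1_g$. Our first result needs no hypothesis on $p$ or on the reduction.

\begin{introthm}\label{thm:e}
For every smooth cubic fourfold over $K$, the image of $\reg_p$ contains $H^1_e$.
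\end{introthm}

In the case of good reduction, $H^1_g/H^1_e$ measures the Tate classes of the special fiber. We call that fiber \emph{supersingular} if all Frobenius eigenvalues on its $H^4(2)$ are roots of unity.

\begin{introthm}\label{thm:g}
Suppose that $p\geq5$ and that $Y$ reduces to a smooth cubic fourfold which is not supersingular. Then the image of $\reg_p$ is $H^1_g$, and $\reg_\ell$ is surjective for every $\ell\neq p$.
\end{introthm}

\begin{introthm}\label{thm:tors}
Under the same hypotheses, let $F$ be the hyperk\"ahler fourfold of lines on $Y$. Then the torsion subgroup of $\CH^2(F)$ is finite, and that of $\CH_1(Y)$ has finite exponent.
\end{introthm}

These theorems apply to cubics with algebraically independent coefficients, for which $F$ has Picard number one and there is no associated K3 surface. For generic surfaces of higher degree in $\PP^3$ the analogous statements can fail, as Asakura and Saito showed \cite{AS,As}. The closest positive results concern special surfaces: products of elliptic curves (Langer--Saito \cite{LS} and Spiess \cite{Sp}, after Flach and Mildenhall), the Fermat quartic \cite{Ot}, and, away from $p$, abelian surfaces \cite{Sr}. Over $\C$, higher cycles on general cubic fourfolds and K3 surfaces were constructed in \cite{Co,CL}. We do not obtain Theorems \ref{thm:g} and \ref{thm:tors} for supersingular or bad reduction, and we prove nothing about the conjecture over number fields.

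The geometric input is the observation of Voisin \cite{Vo} and Donagi--Markman \cite{DM} that the lines in a hyperplane section of $Y$ form a Lagrangian surface in $F$. A loop in a configuration of such surfaces gives a higher cycle once certain Albanese classes are torsion, and there are exactly as many of these conditions as there are parameters. The number of loops grows quadratically with the number of surfaces, so the conditions have solutions with $\Q_p$-coefficients. We approximate these by rational coefficients and restore the conditions by moving the hyperplanes. This is a $p$-adic relative of M.~Green's density argument for Noether--Lefschetz loci. Theorem \ref{thm:g} also uses the Tate conjecture and degenerations of rational curves, in the spirit of \cite{BHT}.

A word on notation: $L$ always denotes a finite extension of $K$, and $\Tr$ its trace to $\Q_p$. For a de Rham representation $E$ of the Galois group of $L$ we put $t(E)=D_\dR(E)/\Fil^0$, so that $H^1_e(L,E)$ is the image of $\exp:t(E)\to H^1(L,E)$. Homology is geometric \'etale homology with $\Q_p$-coefficients. We suppress universal signs.

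\section{Hyperplane sections and loops}

\subsection{}\label{ss:setup}
By \cite{BD}, $F$ is of $K3^{[2]}$-type, with a symplectic form $\omega$, and the first order deformations of $Y$ are identified with the polarized ones of $F$. The universal line $P$ induces isomorphisms
\[
P^*:H^4(Y_{\bar K})(1)\to H^2(F_{\bar K}),\qquad P_*:H_2(F)\to H^4(Y_{\bar K})(3).
\]
Corestriction is surjective on $H^1$, $H^1_e$ and $H^1_g$, so for Theorems \ref{thm:e} and \ref{thm:g} we may enlarge $K$. We assume that all algebraic classes in these groups come from cycles over $K$. Let $V$ be the quotient of $H_2(F)\simeq H^4(Y_{\bar K})(3)$ by its algebraic part. That part is a direct summand and a sum of copies of $\Q_p(1)$. Its $H^1$ is spanned by the regulators of \emph{decomposable} cycles, the products of a surface with a constant. We may therefore work with $V$.

\subsection{}
Let $B\subset\check\PP^5$ be the set of hyperplanes $b$ for which $Z_b=Y\cap b$ is smooth, and let $T_b$ be its tangent space at $b$. The lines on $Z_b$ form a smooth connected surface $S_b\subset F$ of irregularity $5$. It is the zero locus of the section $b$ of the dual tautological bundle. Primitive classes in $H^4(Y)$ vanish on $Z_b$, so primitive classes in $H^2(F)$ vanish on $S_b$. Hence $S_b$ is Lagrangian, $H_2(S_b)$ maps to zero in $V$, and $\omega$ gives isomorphisms
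\[
T_b\simeq H^0(S_b,N_{S_b/F})\simeq H^0(S_b,\Omega^1).
\]
Thus $T_b^\vee$ is the Lie algebra of $\mathrm{Alb}(S_b)$. Geometrically, $P_*$ identifies $\mathrm{Alb}(S_b)$ up to isogeny with the group of algebraically trivial classes in $\CH_1(Z_b)$ \cite{CG,Mu}.

\subsection{}
A \emph{system} over $L$ is a finite oriented graph with the following data. Each vertex $i$ carries a point $b_i\in B(L)$. Each edge from $i$ to $j$ carries a \emph{link}: a family of morphisms $r:\PP^1\to F$, parameterized by a pointed \'etale neighborhood of $(b_i,b_j)$ in $B_L\times B_L$, such that the member over $(b,b')$ has $r(0)\in S_b$ and $r(\infty)\in S_{b'}$. A point of $F(L)$ at which $S_{b_i}$ and $S_{b_j}$ meet transversally defines a link consisting of constant maps, which we call a \emph{crossing}. The whole system moves with $\bb=(b_i)$ in a $p$-adic neighborhood.

A \emph{loop} is a $1$-cycle $\delta$ of the graph. If its coefficients are integers, the end points of its links form a zero-cycle $D_i$ of degree $0$ on each $S_{b_i}$. The logarithms of the Albanese classes of the $D_i$ give
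\[
\lambda(\delta,\bb)\in\bigoplus_iT_{b_i}^\vee,
\]
an analytic function of $\bb$. We extend it linearly to loops with coefficients in $\Q_p$. A loop is \emph{null} if $\lambda(\delta,\bb)=0$. A null loop is \emph{nondegenerate} if the derivative $H_\delta:\bigoplus T_{b_i}\to\bigoplus T_{b_i}^\vee$ of $\lambda(\delta,\cdot)$ at $\bb$ is invertible. The implicit function theorem gives at once:

\begin{lemma}\label{lem:ift}
Let $\delta$ be a nondegenerate null loop at $\bb$, and let $\delta_n\to\delta$ be loops with rational coefficients. For large $n$ there are $L$-points $\bb_n\to\bb$ such that $\delta_n$ is null at $\bb_n$.\qed
\end{lemma}

\subsection{}\label{ss:xi}
Let $\delta$ be a null loop with rational coefficients. Its Albanese classes are torsion, so $P_*D_i=0$ in $\CH_1(Z_{b_i})_\Q$. Choose rational functions on surfaces in $Z_{b_i}$ which exhibit this. On the other hand, each link gives the ruled surface $r^*P\to Y$, with the coordinate function of $\PP^1$. Weighted by the coefficients of $\delta$, these functions have total divisor $\sum P_*D_i$. The difference of the two collections has divisor zero, and so defines
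\[
\xi(\delta)\in\CH^3(Y_L,1)_\Q.
\]
Crossings contribute no surface to this cycle.

\subsection{}\label{ss:nu}
Suppose that all links are crossings. We then have a complex of smooth projective varieties
\begin{equation}\label{eq:diagram}
\{\text{edges}\}\longrightarrow\coprod_iS_{b_i}\longrightarrow F,
\end{equation}
whose first arrow is the difference of the two end point maps. Let $Q$ be the second homology of the total complex, and $E\subset Q$ the relative group $H_2(F,\coprod S_{b_i})$, both taken modulo the algebraic part of $H_2(F)$. There are exact sequences
\[
0\to V\to E\to\bigoplus_iH_1(S_{b_i})\to0,\qquad 0\to E\to Q\to\{\text{loops}\}\to0.
\]
The second assigns to each loop a class $\nu(\delta)\in H^1(L,E)$, the \'etale class of the relative cycle $(D_i)$. Since $H_1(S_{b_i})$ has no Galois invariants, $H^1(L,V)$ injects into $H^1(L,E)$. If $\delta$ is rational and null, then
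\begin{equation}\label{eq:reg}
\reg_p\xi(\delta)=\nu(\delta)\quad\text{in }H^1(L,V).
\end{equation}
Indeed, $P_*$ identifies $E$ with the corresponding quotient of $H_4(Y,\coprod Z_{b_i})(-1)$. By construction, the image of $\xi(\delta)$ in the higher Chow group of this pair is the relative cycle $(P_*D_i)$.

\section{Small triangles}

Suppose that $S_{b_1},S_{b_2},S_{b_3}$ pass through $x\in F$ and are pairwise transversal there. Each $t_3\in T_xS_{b_3}$ determines $t_i\in T_xS_{b_i}$ with $t_1+t_2+t_3=0$. The \emph{Maslov form} at $x$ is the binary quadratic form $\mu(t_3)=\omega(t_1,t_2)$.

\begin{lemma}\label{lem:choice}
Fix $b_1\in B(\bar K)$ and a neighborhood of it. For every sufficiently large $L$, this neighborhood contains $b_2,b_3\in B(L)$ such that $b_1,b_2,b_3$ are distinct members of a pencil whose base cubic surface is smooth. Moreover, they can be chosen so that this surface has $L$-rational lines $x_1,\dots,x_6$ which span its $\PP^3$ and at which the Maslov forms are anisotropic over $L$.
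\end{lemma}
\begin{proof}
Take a Lefschetz pencil $h_\epsilon$ on $Z_{b_1}$ such that $h_0$ cuts out a cubic surface with one node. Put $b_j=b_1+a_jh_\epsilon$, for small distinct non-zero constants $a_2,a_3$. The six lines through the node span $\PP^3$. Each is the limit of exactly two lines, and these are exchanged by monodromy. Putting $\epsilon=t^2$, we get arcs $x_1(t),\dots,x_6(t)$ of lines.

Along one such arc, let $\Delta_{ij}$ be the determinant of $TS_{b_i}\oplus TS_{b_j}\to TF$. Up to a unit, each $\Delta_{ij}$ is the Jacobian of the scheme of lines over the $\epsilon$-line. Formally, that scheme is $u^2=\epsilon^e$ with $e$ odd. So all $\Delta_{ij}$ have order $e$ in $t$. Up to a unit, $\det\mu$ is $\Delta_{13}\Delta_{23}/\Delta_{12}$, and so it too has odd order. Take $L$ large enough that the arcs are defined over it and the six leading coefficients are squares. For $t\in L$ of large odd valuation, each $\det\mu$ has odd valuation, so $\mu$ is anisotropic.
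\end{proof}

\subsection{}
Fix such data. Choose a basis $e_1,\dots,e_6$ of linear forms with $b_1=e_1$, $b_2=e_2$ and $b_3=e_1+e_2$. For $m$ large, let $\fB_i\subset B(L)$ be the ball of points congruent to $b_i$ modulo $p^m$, and let $\fB$ be the union of the three balls. A line meeting two of them meets the third; we call such a line \emph{admissible}. We trivialize the tangent bundle of $\fB$ by affine coordinates.

From now on $b_i$ denotes a variable point of $\fB_i$. Any two of the three surfaces $S_{b_i}$ have a crossing near $x_k$. These three crossings form a loop $\tau=(b_1,b_2,b_3;k)$, which we call a \emph{triangle}. It is \emph{concurrent} if its crossings coincide, as they do when the $b_i$ are collinear.

Let $\tau$ be concurrent at $x$. A tangent vector $u\in\bigoplus T_{b_i}$ opens it into an infinitesimal triangle with sides $t_i(u)\in T_xS_{b_i}$. Every triple $(t_i)$ with sum zero occurs, because $T_b$ surjects onto each normal space of $S_b$. In particular the concurrent triangles form a smooth locus of codimension $2$.

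\subsection{}\label{ss:dual}
The dual of $t(V)$ is the transcendental part $\cA$ of $\Fil^1H^2_\dR(F_L)$. For a system of crossings, an element of $t(E)^\vee$ consists of a class $\gamma\in\cA$ and a lift of it to $\Fil^1H^2_\dR(F,S_{b_i})$ for each vertex $i$.

Now $\omega$ identifies $\ker(\Omega^1_F\to\Omega^1_{S_b})$ with $\ker(T_F\to N_{S_b/F})$. Therefore $\mathrm{gr}^1H^2_\dR(F,S_b)$ is the space of first order deformations of the pair $(F,S_b)$. Choose, linearly in $\gamma\in\cA$, a first order deformation $Y_\gamma\subset\PP^5$ of $Y$ which induces the image of $\gamma$ in $H^1(T_F)$. We take $Y_\omega$ to be constant. Moving the hyperplane $b$ with velocity $v\in T_b$, and intersecting with $Y_\gamma$, deforms the pair. This gives each lift of $\gamma$ exactly once. We obtain
\[
t(E)^\vee=\cA\oplus\bigoplus_iT_{b_i}.
\]
We say that $(\gamma,v)$ \emph{preserves} a concurrent triangle if its line $x$ deforms to a line of $Y_\gamma$ lying in the three moving hyperplanes.

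\begin{proposition}\label{prop:period}
For $m$ large there are $I_\tau\in t(E)$, depending analytically on the triangle $\tau$, such that $\nu(\tau)=\exp I_\tau$ and the following hold.
\begin{enumerate}
\item $I_\tau(0,v)=\langle\lambda(\tau),v\rangle$.
\item If $\tau$ is concurrent, then $I_\tau=0$. The derivatives $(\partial_uI)_\tau(\gamma,v)$ then vanish for all $u$ if and only if $(\gamma,v)$ preserves $\tau$.
\item The function $W(\tau)=I_\tau(\omega,0)$ has differential $\lambda(\tau)$, so the derivative $H_\tau$ of $\lambda(\tau)$ is symmetric. If $\tau$ is concurrent, then $H_\tau(u,u)=\mu(t_3(u))$.
\end{enumerate}
\end{proposition}
\begin{proof}
As $\tau$ varies in an \'etale neighborhood of the initial triangle $\tau_0$, the groups $Q_\tau$ form a local system. Scholze's comparison theorem \cite[Theorem 8.8]{Sc} is functorial on the level of complexes, and so applies to \eqref{eq:diagram}. It shows that this local system is de Rham, and that its vector bundle is de Rham homology with the Gauss--Manin connection. By Shimizu's theorem \cite{Sh}, a de Rham local system is potentially horizontally semistable near any classical point. Consequently, on a small polydisc, parallel transport is induced by an isomorphism of $(\varphi,N,\mathrm{Gal})$-modules $D_{\mathrm{pst}}(Q_{\tau_0})\simeq D_{\mathrm{pst}}(Q_\tau)$; see \cite[\S3]{BS}.

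If $\tau$ is concurrent at $x$, replacing $F$ and each $S_{b_i}$ by the point $x$ gives a Galois invariant lift of $\tau$ to $Q_\tau$. This lift is horizontal along the concurrent locus. Transporting it from $\tau_0$ gives a lift $\kappa_\tau\in D_{\mathrm{cris}}(Q_\tau)^{\varphi=1}$ of every nearby $\tau$. Let $I_\tau$ be its image in $t(Q_\tau)=t(E)$. Then $\nu(\tau)=\exp I_\tau$, by the exact sequence defining the exponential \cite[3.8.4]{BK}.

The remaining assertions concern Taylor series of horizontal sections, so we may check them over $\C$. There $\kappa_\tau$ is a small $2$-simplex $\sigma$ whose $i$-th side $\sigma_i$ lies in $S_{b_i}$. Near $x$, represent $(\gamma,v)$ by a closed $2$-form $\theta$ and $1$-forms $\eta_i$ on $S_{b_i}$ with $d\eta_i=\theta|_{S_{b_i}}$. Then
\[
I_\tau(\gamma,v)=\int_\sigma\theta-\sum_i\int_{\sigma_i}\eta_i.
\]
This gives (1). At a concurrent triangle the derivative is $-\sum\eta_i(t_i(u))$. It vanishes for all $u$ exactly when the $\eta_i(x)$ are restrictions of a single covector. Under $\omega$, the $\eta_i$ are the normal velocities of the three surfaces in a local trivialization of the deformation of $F$. This proves (2).

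Finally, $W=\int_\sigma\omega$. Stokes' formula gives $dW=\lambda$. To second order, $W$ is the area $\frac12\omega(t_1,t_2)$ of the infinitesimal triangle.
\end{proof}

We also take $m$ so large that the Maslov form of every concurrent triangle is anisotropic, and that the six common lines of every collinear triple span a $\PP^3$.

\section{The Bloch--Kato exponential}

\begin{lemma}\label{lem:proj}
Let $v$ be a continuous vector field on $\fB$ which preserves, to first order, the collinearity of triples in $\fB_1\times\fB_2\times\fB_3$. Then $v$ is the restriction of a global vector field on $\check\PP^5_L$.
\end{lemma}
\begin{proof}
This is an infinitesimal form of the fundamental theorem of projective geometry. Varying one point of a triple at a time, we see that each admissible line has a first order motion carrying all of its points in $\fB$.

We first show that $v$ preserves the collinearity of distinct points $c,c',c''\in\fB_1$. Take $b\in\fB_3$ off their line. The moving lines $cb$ and $c'b$ span a moving plane. There is a line through $c''$ which meets these two lines at distinct points near $b$. It is admissible, so $c''$ stays in the moving plane. Intersecting two such planes proves the claim.

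Choose independent points $c_0,\dots,c_5\in\fB_1$, and for $j=2,\dots,5$ a third point $d_j\in\fB_1$ on the line $c_1c_j$. After subtracting a global vector field, $v$ vanishes at the $c_i$. It is then tangent to $c_1c_j$ at $d_j$, and subtracting a diagonal vector field makes it vanish there too. Take affine coordinates $y_1,\dots,y_5$ in which $c_0$ is the origin, $c_i$ is the $i$-th coordinate direction, and $d_j$ is the sum of the first and $j$-th directions. We work in a small polydisc in $\fB_3$ on which no $y_i$ vanishes.

The lines through $c_1,\dots,c_5$ show that $v=(\phi_1(y_1),\dots,\phi_5(y_5))$. Those through the $d_j$ show that $\phi_i(y_i+h)-\phi_i(y_i)=A(h)$ is independent of $i$ and $y_i$. The function $A$ is additive and continuous, so it extends to a $\Q_p$-linear endomorphism of $L$. The lines through the origin give
\[
\phi_i(ay_i)-a\phi_i(y_i)=\kappa\,y_i
\]
for $a$ near $1$, with $\kappa$ independent of $i$, and therefore a function of $a$ alone. Taking differences, we find $A(ah)-aA(h)=\kappa(a)h$. It follows that $h\mapsto A(h)-A(1)h$ is a derivation of $L/\Q_p$, and so is zero. Thus $v$ is affine on the polydisc, and after a further subtraction it vanishes there.

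Every admissible line meeting the polydisc is now stationary. A point of $\fB_1\cup\fB_2$ lies on many such lines, so $v$ vanishes there. The same argument then applies to all of $\fB_3$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\gamma\in\cA$, and let $v$ be a continuous vector field on $\fB$. If $(\gamma,v)$ preserves every concurrent triangle, then $\gamma\in L\omega$ and $v=0$.
\end{lemma}
\begin{proof}
For a collinear triple, the three moving hyperplanes contain six moving lines, hence a moving $\PP^3$. So they remain collinear, and by Lemma \ref{lem:proj} the field $v$ comes from an infinitesimal change of coordinates. Undo this change. The hyperplanes are now stationary, and $Y_\gamma$ has an equation $f+\epsilon g$, where $f$ defines $Y$.

A line $x\in F(L)$ near $x_1$ lies in some $b_1\in\fB_1$ and some $b_2\in\fB_2$. By transversality it has a unique deformation inside $Y_\gamma\cap b_1\cap b_2$. This deformation lies in every $b_3\in\fB_3$ containing $x$, and these hyperplanes cut out $x$. So it is constant, and $g$ vanishes on $x$. Such lines are Zariski dense in $F$, whence $g\in Lf$.

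Thus $Y_\gamma$ is a trivial deformation, which means that $\gamma\in L\omega$. The original $Y_\gamma$ was therefore constant, and $v$ is an infinitesimal automorphism of $Y$. Hence $v=0$.
\end{proof}

\subsection{}
Let $\mathcal N_n\subset\fB$ be a set of representatives modulo $p^n$ which contains the initial $b_1$. It is the vertex set of a system whose edges are the crossings near $x_1,\dots,x_6$ between members of different balls. For a $\Q_p$-linear combination $\delta$ of triangles of this system, define $I_\delta\in t(E)$ by linearity. Then $\nu(\delta)=\exp I_\delta$, and $\delta$ is null exactly when $I_\delta\in t(V)$. The following is our main technical result.

\begin{proposition}\label{prop:net}
For $n$ large, the vectors $I_\tau$ span $t(E)$ over $\Q_p$, and some combination of triangles is a nondegenerate null loop.
\end{proposition}
\begin{proof}
We use supremum norms. Twice we will pass to a limit in the following way. Given vector fields $v_n$ on $\mathcal N_n$ of norm at most $1$, a subsequence of their graphs converges in the Hausdorff metric to a compact set $G$ which projects onto $\fB$. If $G$ has one point in each fiber, it is the graph of a continuous vector field $v$, and $|v|=\lim|v_n|$.

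\emph{Step 1.} We claim that there is a constant $C$ such that, for all large $n$ and all $(\gamma,v)\in t(E)^\vee$,
\begin{equation}\label{eq:est}
|(\gamma,v)|\leq C\max_\tau|\Tr I_\tau(\gamma,v)|.
\end{equation}
By duality this implies the first assertion.

If the claim fails, we find $(\gamma_n,v_n)$ of norm between $|p|$ and $1$ for which the maximum tends to zero. Pass to limits $\gamma$ and $G$. Then $\Tr I_\tau(\gamma,v)=0$ for every triangle in $\fB$ and every choice of points of $G$ above its vertices. Let $\eta\in H^0(S_{b_3},\Omega^1)$ be the difference of two points of $G$ above $b_3$. The integral of $\eta$ along the third side has trace zero for all $b_1,b_2$. As $b_1$ varies, one end point of this side fills an open subset of $S_{b_3}(L)$. So $\Tr\eta(t)=0$ for all tangent vectors $t$ there, and $\eta=0$. The same holds in the other two balls, so $G$ is the graph of a continuous $v$.

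Now approach a concurrent triangle in the direction $u$. Since $I_\tau$ vanishes there, continuity of $v$ suffices to give $\Tr(\partial_uI)_\tau(\gamma,v)=0$. As $u$ ranges over an $L$-vector space, we can drop the trace. By Proposition \ref{prop:period}(2) and Lemma \ref{lem:rigid}, we have $v=0$ and $\gamma=a\omega$. Then $\Tr(aW)=0$ identically. Since $dW$ is not identically zero, $a=0$. This contradicts the normalization.

\emph{Step 2.} Suppose that, for infinitely many $n$, every null combination of triangles is degenerate. Choose one, $\delta$, for which $H_\delta$ has maximal rank, and take $v_n\in\ker H_\delta$ of norm $1$. Then $H_{\delta'}(v_n,v_n)=0$ for every null combination $\delta'$. Otherwise the symmetric matrix $H_\delta+aH_{\delta'}$ would have larger rank for small non-zero $a\in\Q_p$. There is therefore a $\Q_p$-linear map $\psi_n:\bigoplus_{b\in\mathcal N_n}T_b^\vee\to L$ with
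\[
H_\tau(v_n,v_n)=\psi_n(\lambda(\tau))
\]
for all triangles of $\mathcal N_n$. The left side is bounded independently of $n$ and $\tau$. Write each $\Q_p$-coordinate of $\psi_n$ as $\Tr\langle\cdot,w\rangle$, and apply \eqref{eq:est} to $(0,w)$. This shows that the $\psi_n$ are uniformly bounded.

Let $G$ be a limit of the graphs of the $v_n$. If $\tau_n$ converges to a concurrent triangle $\tau$, then $\lambda(\tau_n)\to0$, so $H_{\tau_n}(v_n,v_n)\to0$. Hence $\mu(t_3(v))=0$ for every choice $v$ of points of $G$ above the vertices of $\tau$. By anisotropy, $t_3(v)=0$. That is, $(0,v)$ preserves $\tau$.

Each $b_3\in\fB_3$ belongs to a collinear triple. So the lines at which it belongs to a concurrent triangle fill a non-empty open subset of $S_{b_3}(L)$. Two points of $G$ above $b_3$ have the same normal component at all these lines, and are therefore equal. Again the same holds in the other balls. Thus $G$ is the graph of a continuous vector field of norm $1$, contrary to Lemma \ref{lem:rigid}.
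\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:e}]
Fix a system as in Proposition \ref{prop:net}. Let $R\subset H^1(L,V)$ be the $\Q_p$-span of the regulators of cycles supported on the $Z_b$, for $b\in\fB$. It is finite dimensional, and so closed.

Let $\delta$ be a nondegenerate null combination of triangles. Approximate its coefficients by rational numbers and apply Lemma \ref{lem:ift}. By \eqref{eq:reg} and Proposition \ref{prop:period}, the resulting cycles have regulators $\exp I_{\delta_n}(\bb_n)$. These converge to $\exp I_\delta$, which therefore lies in $R$.

Any $w\in t(V)$ equals $I_{\delta'}$ for a null combination $\delta'$. For all but finitely many $a\in\Q_p$, the loop $\delta'+a\delta$ is nondegenerate. Hence
\[
\exp w=\exp I_{\delta'+a\delta}-a\exp I_\delta\in R.
\]
We conclude by \ref{ss:setup}.
\end{proof}

\section{Tate classes and torsion cycles}

\subsection{}
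We now impose the hypotheses of Theorem \ref{thm:g}. Let $k$ be the residue field of $K$. Then $F$ also has good reduction. Write $Y_0$ and $F_0$ for the special fibers over $\bar k$, and $h$ for the hyperplane class of $Y$. Let $N$ be the $\Q$-space of codimension two cycles on $Y_0$ modulo homological equivalence, so that $P^*$ embeds $N$ in $\NS(F_0)_\Q$.

We use from \cite[Corollary 6 and its proof]{Ch} that $H^2(F_0,\mathcal O)$ has dimension one, and that the Tate conjecture holds for $H^4(Y_0)$ and $H^2(F_0)$. Thus, for $\ell\neq p$,
\[
H^2(F_0,\Q_\ell(1))=(N\otimes\Q_\ell)\oplus T,
\]
where no Frobenius eigenvalue on $T$ is a root of unity. By hypothesis $T\neq0$. The sum is orthogonal for the Beauville--Bogomolov form $q$, which is nondegenerate and satisfies $\int y^4=3q(y,y)^2$.

\begin{lemma}\label{lem:ruled}
The variety $F_0$ is not uniruled. If $\gamma\in\NS(F_0)_\Q$, and a prime divisor $D\subset F_0$ is covered by a family of rational curves on which $\gamma$ has degree zero, then $q(D,\gamma)=0$.
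\end{lemma}
\begin{proof}
Let $\PP^1\times\Sigma\to F_0$ be generically finite onto its image. Choose a compactification $\bar\Sigma$ on which its restriction to $0\times\Sigma$ extends to a map $j:\bar\Sigma\to F_0$. By de Jong's theorem there is a smooth projective $M$, generically finite over $\PP^1\times\bar\Sigma$, on which our map becomes a morphism $\pi:M\to F_0$. Let $s:M\to\bar\Sigma$ be the projection.

A class $y\in T$ has degree zero on all curves. By the K\"unneth formula, $\pi^*y-s^*j^*y$ vanishes on a dense open subset of $M$, and so is a combination of divisor classes. Everything is defined over a finite field, and comparing Frobenius eigenvalues gives $\pi^*y=s^*j^*y$.

Choose $y\in T$ with $q(y,y)\neq0$. If $\dim\Sigma=3$, we get $y^4=0$, which is absurd. In the second situation $\dim\Sigma=2$, and $\pi^*y^2$ is a multiple of the class of a general fiber of $s$. Therefore $0=\int D\,\gamma\,y^2=q(D,\gamma)q(y,y)$.
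\end{proof}

\begin{lemma}\label{lem:span}
The space $\NS(F_0)_\Q$ is spanned by the Pl\"ucker class and the components of the reductions of uniruled divisors on $F_{\bar K}$.
\end{lemma}
\begin{proof}
We use two facts about projective manifolds of $K3^{[2]}$-type over $\C$. First, every ample class has a multiple which is a sum of uniruled prime divisors \cite{CMP}. Second, in a projective family of such manifolds, a uniruled prime divisor of a special fiber is, after base change, a component of the limit of a family of uniruled divisors \cite{BMP}.

Let $U$ be the scheme of smooth cubic equations over $\Z_{(p)}$, with its universal variety of lines $\mathcal F$. Take a line bundle on $F_0$ which is not proportional to the Pl\"ucker class. In the completion of $U$ at $Y_0$, its deformation locus is cut out by one equation. If this locus had no point of characteristic zero, the generic cubic in characteristic $p$ would have a non-zero primitive algebraic class. By irreducibility of monodromy all of its classes would be algebraic, contrary to $T\neq0$. So the bundle extends to the variety of lines $F'$ of some lift $Y'$ of $Y_0$. By the first fact, it is enough to treat the reduction of a uniruled prime divisor $D'\subset F'$.

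Apply the second fact to a curve in $U_\C$ joining $Y'$ to a very general point. Uniruled divisors on a non-uniruled variety do not move, so the resulting divisor is defined over the algebraic closure of the function field of $U$. The closure of its image is a divisor $\mathcal D\subset\mathcal F$ which contains $D'$, and all of whose fibers are covered by rational curves. By Lemma \ref{lem:ruled}, $\mathcal D$ does not contain $F_0$. It is therefore a relative Cartier divisor near that fiber. Its restriction to $F$ has uniruled components, and its reduction contains the reduction of $D'$.
\end{proof}

\begin{proposition}\label{prop:bdry}
For $L$ sufficiently large, the boundary map $\partial:\CH^3(Y_L,1)_\Q\to N$ is surjective.
\end{proposition}
\begin{proof}
The intersection form on $N$ is nondegenerate, by the Hodge index theorem on $F_0$. Let $z\in N$ be orthogonal to the image of $\partial$ for all $L$, and put $\gamma=P^*z$. We must show that $\gamma=0$. Decomposable cycles show that $z$ is orthogonal to all classes coming from $Y_{\bar K}$. In particular, $\gamma$ is primitive and has degree zero on the reduction of any curve in $F_{\bar K}$.

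Let $\PP^1\times\Sigma\to F_{\bar K}$, $(t,\sigma)\mapsto r_\sigma(t)$, be generically finite onto a divisor, with $\Sigma$ smooth and connected. We will show that $\gamma$ has degree zero on each \emph{component} of the reduction of each $r_\sigma$. These curves have bounded degree and cover the reduction of the divisor. Lemmas \ref{lem:ruled} and \ref{lem:span} will then give $\gamma=0$.

\emph{Step 1: links.} The tuples $(\sigma,t,t',b,b')$ with $r_\sigma(t)\in S_b$ and $r_\sigma(t')\in S_{b'}$ form an irreducible variety of dimension $10$. We claim that it dominates $B\times B$.

The hyperplanes containing some line $r_\sigma(t)$ form an irreducible hypersurface $H_\sigma\subset\check\PP^5$. It suffices to show that these hypersurfaces form a two-dimensional family. If not, a general $H_\sigma$ contains a two-dimensional family of $3$-planes, and so is a hyperplane. The dual point of $Y$ then lies on a two-dimensional family of lines. There are only finitely many such points, because the Gauss map is finite and has zero differential at each of them. Their lines cannot fill a divisor of $F$, which proves the claim. A general tuple therefore defines a link, once we use a coordinate $\phi$ on $\PP^1$ with divisor $t-t'$.

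Also, every line of $Y_0$ lies in a smooth hyperplane section. Otherwise the two independent polar quadrics attached to that line would vanish on a divisor of $Y_0$. The partial derivatives of the cubic form a regular sequence, so this divisor would have degree at most $4$ and would be a hyperplane section. The two quadrics would then have a common factor, a contradiction.

Consequently, any $(\sigma,t,t')$ with $t\neq t'$ can be approximated $p$-adically by a link whose hyperplanes $b,b'$ are general and cut out threefolds with smooth reduction.

\emph{Step 2: cycles.} Given such a link, enlarge $L$ and add a crossing of $S_b$ with $S_{b'}$, so as to obtain a loop $\delta_0$. Adjoin a system as in Proposition \ref{prop:net} through $b$, and another through $b'$. By Lemma \ref{lem:choice}, we can arrange that all the hyperplane sections involved have smooth reduction.

The sum $\delta$ of nondegenerate null loops of these two systems is nondegenerate for the whole system. Approximate it by rational loops in which $\delta_0$ has a non-zero coefficient. Lemma \ref{lem:ift} and \ref{ss:xi} give a cycle $\xi$, whose link $r$ is as close to $r_\sigma$ as we like.

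Enlarging $L$ beforehand, fix a regular semistable model $\mathcal P$ of $\PP^1$ on which $r_\sigma$ extends, and such that each component of the special fiber meets a section. Any sufficiently close $r$ extends to $\mathcal P$ with the same reduction, and the vertical part $\mathrm{div}_0(\phi)$ of the divisor of $\phi$ is unchanged by small perturbations. The part of $\xi$ supported on hyperplane sections has boundary in $\Q h^2$, by the Lefschetz theorem for their smooth reductions. The rest has boundary a non-zero multiple of $P_*r_*\mathrm{div}_0(\phi)$. Hence
\[
r_\sigma^*\gamma\cdot\mathrm{div}_0(\phi)=0.
\]

Since $r_\sigma^*\gamma$ has total degree zero, there is a vertical $\Q$-divisor $G$ on $\mathcal P$ with the same degree on each component. The last equation says that $G$ has the same coefficient on the components met by $t$ and $t'$. These points were arbitrary, so $G$ is a multiple of the fiber. Thus $r_\sigma^*\gamma$ has degree zero on every component.
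\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:g}]
We work over a sufficiently large $L$. For $\ell\neq p$, the residue map identifies $H^1(L,H^4(Y_{\bar K},\Q_\ell(3)))$ with the space $N\otimes\Q_\ell$ of Tate classes, since the unramified part vanishes by weights. It carries $\reg_\ell$ to $\partial$, so $\reg_\ell$ is surjective.

The image of $\reg_p$ lies in $H^1_g$ by \cite[Theorem B]{NN}. Let $A\subset N$ be the space of classes coming from $Y$. By \cite[3.8]{BK}, the Tate conjecture, and the Katz--Messing comparison of crystalline and $\ell$-adic Frobenius polynomials,
\[
\dim H^1_g(L,V)/H^1_e(L,V)\leq\dim N/A.
\]

We claim that $\ker\reg_p\subset\ker(\partial\otimes\Q_p)$. Indeed, if $\reg_p\xi=0$, a non-zero multiple of $P^*\xi$ lies in $\CH^2(F_L,1)\otimes\Z_p$ and has trivial class in $H^3(F_L,\Z_p(2))$. By the Merkurjev--Suslin theorem, $\CH^2(F_L,1)/p^n$ injects into $H^3(F_L,\Z/p^n(2))$. So this multiple is divisible by every power of $p$, and its boundary in $\NS(F_0)\otimes\Z_p$ vanishes.

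In the proof of Theorem \ref{thm:e}, take $\fB$ to consist of hyperplane sections with smooth reduction. Then $H^1_e(L,V)$ is spanned by cycles with boundary in $A$. Decomposable cycles have boundary in $A$ as well. By the claim, any $\xi$ whose regulator projects into $H^1_e(L,V)$ has $\partial\xi\in A\otimes\Q_p$. Proposition \ref{prop:bdry} now gives $\dim N/A$ regulators which are independent modulo $H^1_e(L,V)$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tors}]
Applying $P^*$ to Theorem \ref{thm:g}, we see that the regulators of $\CH^2(F,1)$ span $H^1_g(K,H^2(F_{\bar K},\Q_p(2)))$. For a variety with good reduction and $p\geq5$, this implies that the $p$-primary torsion of $\CH^2$ is finite \cite[Theorem 3.1.1]{SS}.

Let $\Lambda$ be the prime-to-$p$ part of $\Q/\Z$. By Bloch's exact sequence, the remaining torsion is a subquotient of
\[
H^3(F,\Lambda(2))\big/\bigl(\CH^2(F,1)\otimes\Lambda\bigr).
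\]
The geometric cohomology of $F$ is torsion free and even, so the residue map identifies the numerator with $H^2(F_k,\Lambda(1))$. By Proposition \ref{prop:bdry} and a norm argument, the denominator maps onto $\Pic(F_k)\otimes\Lambda$. The quotient is the prime-to-$p$ part of the Brauer group of $F_k$. This is finite by the Tate conjecture \cite[\S4]{Ta}.

Finally, let $g$ be the Pl\"ucker class, and consider the correspondence $\Gamma=P_*\circ g^2\circ P^*\in\CH^4(Y\times Y)$. It is defined on the fiber square of the universal cubic. Away from the diagonal, that fiber square is open in a projective bundle over the complement of the diagonal in $\PP^5\times\PP^5$. Hence, with rational coefficients,
\[
\Gamma=c\,\Delta_Y+\sum_ic_i\,h^i\times h^{4-i},
\]
where $c\neq0$ by the hard Lefschetz theorem on $F$. The products act trivially on $1$-cycles of degree zero. So a fixed non-zero multiple of the identity of $\CH_1(Y)_{\mathrm{tors}}$ factors through the finite group $\CH^2(F)_{\mathrm{tors}}$.
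\end{proof}

\end{document}
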